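# Chebyshev's bias and independence of zeros over a fixed finite field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $q$ be any odd prime power. We prove unconditionally that, as $n\to\infty$, Chebyshev's bias holds for 100% of the quadratic characters of $\mathbb F_q[x]$ whose conductor has degree $n$, and we give an asymptotic formula for the bias. We also prove that 100% of the zeros of their $L$-functions are simple, and that on average at least a third of the Frobenius angles are linearly independent. When $n$ is a power of 2, we prove the full linear independence hypothesis for a positive proportion of prime conductors.

## 1. Introduction

Let $\mathcal H_n$ be the set of monic squarefree polynomials of degree $n\ge3$ in $\mathbb F_q[x]$, with $q$ odd. A *prime* is a monic irreducible polynomial. For $f\in\mathcal H_n$, put $\chi_f=(\frac{\cdot}{f})$ and $g=\lfloor (n-1)/2\rfloor$. Then
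$$\mathcal L_f(u)=\prod_P(1-\chi_f(P)u^{\deg P})^{-1}=(1-u)^{n-1-2g}Z_f(u),\qquad Z_f(u)=\prod_{j=1}^{2g}(1-\sqrt q\,\gamma_ju).$$
Here $Z_f$ is the numerator of the zeta function of the curve $Y^2=(-1)^nf(x)$. By Weil's theorem $|\gamma_j|=1$, and we may take $\gamma_{g+j}=\overline{\gamma_j}$.

Let $\nu_f$ be the order of vanishing of $Z_f$ at $q^{-1/2}$. Let $\rho_f\le g$ be the *angle rank*, that is, the rank of the multiplicative group generated by the $\gamma_j$. The linear independence hypothesis **LI** says that $\rho_f=g$. Equivalently, $\pi$ and the arguments of $\gamma_1,\dots,\gamma_g$ are linearly independent over $\mathbb Q$.

Let $\delta_f$ and $\delta_f^{\le}$ be the natural densities, when they exist, of the sets of $k$ for which
$$\sum_{\deg P=k}\chi_f(P)<0\qquad\text{and}\qquad\sum_{\deg P\le k}\chi_f(P)<0,$$
respectively. *Chebyshev's bias* is the assertion that these densities exceed $1/2$. For prime $f$ this is the race between nonresidues and residues.

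### Previous results

Over $\mathbb Q$, the bias was established by Rubinstein and Sarnak [RS], and asymptotic formulas for it by Fiorilli and Martin [FM]. Both works assume GRH and LI. Cha [Ch] proved the function field analogue under LI, and showed that LI can fail. Unconditional biases are known in special constructions, such as [FJ].

Kowalski [Ko] proved that LI is generic in certain families when the genus is fixed and $q\to\infty$; see also [PG]. Bailleul, Devin, Keliher and Li [BDKL] extended this to $\mathcal H_n$. They defined three exceptional biases in terms of
$$\Delta_f(k)=\tfrac{1+(-1)^k}{2}+\sum_j\gamma_j^k.$$
The bias is *complete* if $\Delta_f>0$ with density 1, *of lower order* if $\Delta_f=0$ with positive density, and *reversed* if $\Delta_f<0$ with density greater than $1/2$. They showed that all three are rare when $n$ is fixed and $q\to\infty$ through powers of a fixed prime.

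The analogue of the classical problem is the opposite limit, with $q$ fixed and $n\to\infty$. The best results we know there are the following.

* The proportion of complete biases is $O(q^{-1/276})$ [BDKL, using ELS].
* Koymans, Pagano and Shusterman [KPS] proved that $\nu_f=0$ for 100% of $f$ when $q\equiv1\pmod 8$ and $n$ is odd. By [BDKL], such $f$ have no complete bias.
* Bui and Florea [BF] proved that, for odd $n$, at least 67.25% of the zeros are simple on average.

In this limit we know of no result on the direction of the bias for a typical $f$, and of no sequence of moduli of unbounded degree proved to satisfy LI.

### New results

Implied constants depend only on the indicated parameters. In particular, they are independent of $q$.

**Theorem 1.** *Let $n$ be sufficiently large. For all $f\in\mathcal H_n$ outside a proportion $O(\exp(-\frac1{20}(\log n)^{1/4}))$, the following hold for every $\varepsilon>0$.*

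*(a) Both densities exist, ties have density zero in both races, and*
$$\delta_f=\frac12+\frac{2\nu_f+1}{\sqrt{8\pi n}}+O_\varepsilon(n^{-3/2+\varepsilon}),\qquad
\delta_f^{\le}=\frac12+\sqrt{\frac{\sqrt q+1}{\sqrt q-1}}\;\frac{2\nu_f+1}{\sqrt{8\pi n}}+O_\varepsilon(n^{-3/2+\varepsilon}).$$

*(b) All but $O_\varepsilon(n^\varepsilon)$ zeros of $Z_f$, counted with multiplicity, are simple.*

*(c) If the prime factors of $f$ have degrees $d_i$, with odd parts $m_i$, then*
$$\rho_f\ge\tfrac12\sum_i(d_i-m_i)-O_\varepsilon(n^\varepsilon).$$

*Moreover, for all even $n$ outside a set of density zero, (a)–(c) hold for all primes $f$ of degree $n$ outside a proportion $O_A(n^{-A})$, for every $A$.*

By [KPS], one may take $\nu_f=0$ in (a) for 100% of $f$ when $q\equiv 1\pmod 8$ and $n$ is odd. Our proofs do not use this.

**Corollary 2.** *As $n\to\infty$, uniformly in $q$, a proportion $1-o(1)$ of $f\in\mathcal H_n$ satisfy $\frac12<\delta_f,\delta_f^\le<1$ and have no complete, lower order or reversed bias. The mean of $\rho_f$ over $\mathcal H_n$ is at least $(\frac13-o(1))g$.*

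**Theorem 3.** *Let $n\ge8$ be a power of 2, and let $f$ be a prime of degree $n$ such that*
$$\prod_{\substack{1\le k<n/2\\ k\ \mathrm{odd}}}\chi_f(x^{q^k}-x)=-1.\tag{1.1}$$
*Then $f$ satisfies LI, and the Jacobian of $Y^2=f(x)$ is absolutely simple. The proportion of primes of degree $n$ satisfying (1.1) is at least*
$$\frac12-\frac{q}{2(q^2-1)}-O(q^{-n/2})\ \ge\ \frac5{16}-o(1).$$

We do not prove full LI for almost all $f$. Nor do we determine the direction of the bias for prime moduli of odd degree.

### Method

We study the zeros 2-adically. The reduction of $\mathcal L_f$ modulo 2 is well known, and depends only on the degrees $d_i$ (see [C+, Ha]). We compute $\mathcal L_f$ modulo 4 in terms of about $n/2$ quadratic symbols, which we call *spins* by analogy with [FIMR]. Weil's bound shows that the spins are sufficiently random even for fixed $q$. They control the action of the inertia group at 2 on almost all the zeros.

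As in [Gi, Ko], we then view the relations between zeros as a Galois module. The resulting partial independence is enough to carry out the Fourier analysis of [RS, FM].

## 2. The $L$-function modulo 4

Put $[k]=x^{q^k}-x$, the product of the primes of degree dividing $k$. Let $P$ be a prime of degree $d$ with root $\alpha$, and let $\eta$ be the quadratic character of $\mathbb F_{q^d}$. For $d\nmid k$, define the *spin* $e_k(P)\in\mathbb F_2$ by
$$(-1)^{e_k(P)}=\chi_P([k])=\eta(\alpha^{q^k}-\alpha).$$
It depends only on $k$ modulo $d$. Raising $\alpha^{q^{d-k}}-\alpha$ to the power $q^k$ gives
$$e_{d-k}(P)=e_k(P)+\iota,\qquad (-1)^\iota=\eta(-1).\tag{2.1}$$
The constant $\iota$ depends only on $q^d$, and vanishes for even $d$.

**Proposition 2.1.** *Let $f=\prod_if_i$ be a product of distinct primes of degrees $d_i$. There are $c_i\in\mathbb F_2$, depending on $f$, such that*
$$G(u):=(1-qu)\mathcal L_f(u)\equiv\prod_i\bigl(1-u^{d_i}+2S_i(u)\bigr)\pmod 4,\qquad S_i(u)=\sum_{k=1}^{d_i-1}e_k(f_i)u^k+c_iu^{d_i}.$$

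*Proof.* We have $(1+U)^{-1}\equiv(1-U)^{-1}(1+2\sum_{j\ge1}U^j)\pmod 4$. Apply this to each Euler factor with $\chi_f(P)=-1$. Since $\prod_P(1-u^{\deg P})=1-qu$, we get
$$G(u)\equiv\prod_i(1-u^{d_i})\cdot\Bigl(1+2\sum_{k\ge1}a_ku^k\Bigr)\pmod 4,$$
where $a_k$ counts the primes $P\mid[k]$ with $\chi_f(P)=-1$. Thus
$$(-1)^{a_k}=\prod_i\chi_{f_i}\Bigl([k]\Big/\prod_{j:\,d_j\mid k}f_j\Bigr).$$
If $d_j\mid k$, differentiating $[k]$ gives $f_j'\cdot([k]/f_j)\equiv-1\pmod{f_j}$. Define $c_j$ by $(-1)^{c_j}=\chi_{f_j}(-f_j')\prod_{i\ne j}\chi_{f_i}(f_j)$. Then
$$a_k\equiv\sum_{i:\,d_i\nmid k}e_k(f_i)+\sum_{j:\,d_j\mid k}c_j\pmod 2.$$
Hence $\sum_k a_ku^k\equiv\sum_iS_i(u)/(1-u^{d_i})\pmod2$, and the result follows. ∎

Let $P$ be a uniformly random prime of degree $d$. Put $h=\lfloor(d-1)/2\rfloor$ and $\mathbf e(P)=(e_1,\dots,e_h)$.

**Lemma 2.2.** *If $A\subset\mathbb F_2^h$ is an affine subspace of codimension $D$, then*
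$$\mathbb P(\mathbf e(P)\in A)\le8\cdot2^{-3D/5}.$$

*Proof.* We may assume $D\ge1$, so $d\ge3$. Let $\lambda(\mathbf e)=\sum_{j\in J}e_j$ be a nonzero linear form, and put $k=\max J$. The polynomial $\Phi=\prod_{j\in J}[j]$ has degree at most $\frac32q^k$. Every element of degree $k$ over $\mathbb F_q$ is a simple root of it. So Weil's bound [LN, Theorem 5.41] applies:
$$\Bigl|\sum_{\alpha\in\mathbb F_{q^d}}\eta(\Phi(\alpha))\Bigr|\le q^{d/2}\deg\Phi.\tag{2.2}$$
At most $\frac32q^{d/2}$ elements of $\mathbb F_{q^d}$ have degree less than $d$. Therefore $|\mathbb E(-1)^{\lambda(\mathbf e)}|\le6q^{k-d/2}$.

Put $l=\lceil2D/5\rceil$. Let $V$ be the space of linear forms that are constant on $A$ and do not involve the last $l$ coordinates. Then $\dim V\ge D-l$, so
$$\mathbb P(\mathbf e\in A)\le\frac1{|V|}\sum_{\lambda\in V}|\mathbb E(-1)^{\lambda(\mathbf e)}|\le2^{l-D}+6\cdot3^{-l}\le8\cdot2^{-3D/5}.\qquad∎$$

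It will be important that the exponent $3/5$ exceeds $1/2$.

## 3. Factorization types

In Sections 3–7, $n$ exceeds a suitable absolute constant, and
$$y=\exp((\log n)^{1/4}),\qquad T=\exp((\log n)^{4/5}),\qquad B=yT,\qquad w=2\lfloor y^{1/3}\rfloor.$$
Thus $y$ grows faster than any power of $\log n$, while $B\ll_\varepsilon n^\varepsilon$.

An integer is *$y$-smooth* if all its prime factors are at most $y$. Let $\mathbf k=\overline{\mathbb F}_2$, and let $\mathbf k_0$ be the union of the fields $\mathbb F_{2^j}$ with $j$ $y$-smooth. A nontrivial finite extension of $\mathbf k_0$ has degree with no prime factor at most $y$. Hence
$$\text{every element of }\mathbf k\setminus\mathbf k_0\text{ has more than }y\text{ conjugates over }\mathbf k_0.\tag{3.1}$$
For odd $m$, let $\mu_m\subset\mathbf k$ be the group of $m$th roots of unity.

The *type* of $f$ is the multiset of degrees $d_i$ of its prime factors. Write $d_i=N_im_i$, with $N_i$ a power of 2 and $m_i$ odd. Call the type *admissible* if:

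* **(A1)** $\gcd(d_i,d_j)\le y$ for $i\ne j$;
* **(A2)** $\sum_iN_i\le y$;
* **(A3)** $|\mu_{m_i}\cap\mathbf k_0|\le T$ for every $i$;
* **(A4)** some even $d_i$ is at least $ny^{-1/10}$.

**Lemma 3.1.** *The proportion of $f\in\mathcal H_n$ of inadmissible type is $O(y^{-1/20})$. The type $\{n\}$ is admissible for all even $n$ outside a set of density zero.*

*Proof.* There are at most $q^d/d$ primes of degree $d$, and $|\mathcal H_n|\ge\frac23q^n$. So the probability of a type is at most $\frac32$ times its probability as the cycle type of a random permutation of $n$ letters. We may therefore work with permutations. The expected number of cycles of length $d$ is $1/d$. The expected number of ordered pairs of distinct cycles of lengths $d,d'$ is at most $1/(dd')$.

Condition (A1) fails with probability $\ll\sum_{e>y}(\log n/e)^2\ll(\log n)^2/y$. The same bound holds for (A2), since $\mathbb E\sum N_i\ll(\log n)^2$.

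For (A3), let $\mathcal P$ be the set of odd prime numbers modulo which the order of 2 is $y$-smooth. Put $\kappa=1/(6\log y)$. The prime numbers for which this order is at most $X^{1/3}$ divide $\prod_{j\le X^{1/3}}(2^j-1)$, so there are at most $X^{2/3}$ of them. Every other $p\in\mathcal P$ is $1$ modulo a $y$-smooth integer $e>X^{1/3}$. Rankin's trick and Mertens' estimates give
$$|\mathcal P\cap[1,X]|\le X^{2/3}+X^{1-2\kappa}\prod_{p\le y}(1-p^{6\kappa-1})^{-1}\ll X^{1-2\kappa}\log y.$$
Summing dyadically, $\sum_{p\in\mathcal P}p^{\kappa-1}\ll(\log y)^2$. With $e$ running over integers composed of elements of $\mathcal P$, it follows that
$$\sum_{e>T}\frac1e\le T^{-\kappa}\prod_{p\in\mathcal P}(1-p^{\kappa-1})^{-1}
=\exp\Bigl(-\tfrac16(\log n)^{11/20}+O((\log n)^{1/2})\Bigr)\ll y^{-2}.\tag{3.2}$$
If (A3) fails, then $|\mu_{m_i}\cap\mathbf k_0|$ is such an $e$ and divides $d_i$. This has probability $O(y^{-2}\log n)$.

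For (A4), let $\mathcal D$ consist of the integers in $[1,n]$ other than the even ones that are at least $ny^{-1/10}$. Let $p_j$ be the probability that a permutation of $j$ letters has all cycle lengths in $\mathcal D$. Then
$$np_n=\sum_{d\in\mathcal D}p_{n-d}\le\sum_{j\ge0}p_j=\exp\Bigl(\sum_{d\in\mathcal D}\frac1d\Bigr)\ll ny^{-1/20}.$$

Finally, for the type $\{n\}$ with $n$ even, only (A2) or (A3) can fail. For $n\in(X,2X]$, the first fails $O(X/y(X))$ times. The second fails $o(X)$ times, by the estimate (3.2) with parameters $y(2X)$ and $T(X)$. ∎

## 4. The zeros over $\mathbb Q_2$

Fix an embedding of $\overline{\mathbb Q}\subset\mathbb C$ into $\overline{\mathbb Q}_2$, and normalize the valuation by $v(2)=1$. Let $K$ be the maximal unramified extension of $\mathbb Q_2$. It is henselian, with ring of integers $\mathcal O$ and residue field $\mathbf k$. Let $I=\operatorname{Gal}(\overline{\mathbb Q}_2/K)$ be the inertia group. The logarithm of a 2-adic unit always means its 2-adic logarithm. This is a Galois-equivariant homomorphism whose kernel is the group of roots of unity.

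Let $f$ have admissible type. The polynomial $G$ has degree $n$ and reduces to $\prod_i(1-u^{m_i})^{N_i}$ modulo 2, so its roots are units. For $\zeta\in\mathbf k$, let the *cluster* $C_\zeta$ be the multiset of roots of $G$ with residue $\zeta$. It is stable under $I$, and
$$|C_\zeta|=\sum_{i:\,\zeta\in\mu_{m_i}}N_i\le y.$$

Call $\zeta\in\bigcup_i\mu_{m_i}$ *good* if $\zeta\notin\mathbf k_0$. A root of $G$ is *good* if its residue is good, and *bad* otherwise. By (A2) and (A3),
$$\text{there are at most }B\text{ bad roots, counted with multiplicity.}\tag{4.1}$$
The numbers $1$, $1/q$ and $\pm q^{-1/2}$ have residue 1. So good roots are nonreal zeros of $Z_f$. Complex conjugation acts on them by $u\mapsto1/(qu)$, and exchanges $C_\zeta$ with $C_{\zeta^{-1}}$.

A good $\zeta$ has order greater than $y$. By (A1), it lies in exactly one $\mu_{m_i}$, and we say that $f_i$ *owns* $\zeta$. When discussing $\zeta$, we drop the index $i$ from $d,N,m,S$. Let $\tilde\zeta\in\mathcal O$ be the $m$th root of unity lifting $\zeta$, and put
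$$E(V)=\prod_{u\in C_\zeta}(V-u/\tilde\zeta)\in\mathcal O[V].$$
Since $N$ is a power of 2, we can write $E=V^N-1+2R$, with $R\in\mathcal O[V]$ of degree less than $N$.

**Lemma 4.1.** *We have $R(V)\equiv S(\zeta V)$ modulo $(2,V^N-1)$.*

*Proof.* The ring $\mathcal A=\mathcal O[V]/(4,E)$ is local and free over $\mathcal O/4$. In it, $G(\tilde\zeta V)=0$. All factors in Proposition 2.1 except that of the owner are units in $\mathcal A$. Thus $1-V^d+2S(\tilde\zeta V)=0$. Also $V^d=(1-2R)^m=1+2R$ in $\mathcal A$. So $2(S(\tilde\zeta V)-R)=0$, which gives the claim in $\mathcal A/2\mathcal A$. ∎

Let $r_\zeta$ be the residue of $R(0)$. By Lemma 4.1,
$$r_\zeta\in\sum_{k=1}^{m-1}e_{Nk}\,\zeta^{Nk}+\mathbb F_2,\tag{4.2}$$
where the spins are those of the owner. The product of the roots of $E$ is $\pm(1-2R(0))$. The logarithmic series therefore shows that
$$\tfrac12\sum_{u\in C_\zeta}\log u\ \text{ lies in }\mathcal O\text{ and has residue }r_\zeta+r_\zeta^2.\tag{4.3}$$

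If $N\ge2$, let $s_\zeta$ and $b_\zeta$ be the residues of $E(1)/2$ and $E'(1)/2$. As $(V-1)^2$ divides $V^N-1$ modulo 2, Lemma 4.1 gives
$$s_\zeta=S(\zeta),\qquad b_\zeta=\zeta S'(\zeta)+N/2.\tag{4.4}$$
When $s_\zeta\neq0$, put $\theta_\zeta=b_\zeta^N/s_\zeta^{N-1}$.

**Lemma 4.2.** *Suppose that $N\ge2$, $s_\zeta\ne0$ and $b_\zeta\notin\mathbb F_2$. Then the elements of $C_\zeta$ are distinct, and*
$$W_\zeta=\Bigl\{k\in\mathbb Q^{C_\zeta}:\sum_u k_u=0\Bigr\}$$
*is a nontrivial irreducible representation of $I$. The map $k\mapsto\sum_u k_u\log u$ is injective on $W_\zeta$. The isomorphism class of $W_\zeta$ determines $N$ and $\theta_\zeta$.*

*Proof.* The polynomial $E(1+X)$ is Eisenstein. So a root $V_0$ of $E$ generates an extension $L/K$ of degree $N$, with uniformizer $\pi_0=V_0-1$.

*Irreducibility.* All nonleading coefficients of $E(V_0+X)/X$ lie in $2\mathcal O_L$. The constant coefficient is $E'(V_0)$, and $E'(V_0)/2$ has residue $b_\zeta$. Put $\varpi=2^{1/(N-1)}$, substitute $X=\varpi X_1$, and divide by 2. The resulting monic polynomial reduces to $X_1^{N-1}+b_\zeta$, which is separable.

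By Hensel's lemma, $E$ splits over $L(\varpi)$, and every other root $V_1$ satisfies $v(V_1-V_0)=1/(N-1)$. Since $v(L^\times)=\frac1N\mathbb Z$, we get $[L(V_1):L]=N-1$. Thus the Galois group $\Gamma$ of $E$ over $K$ is doubly transitive of order $N(N-1)$. Hence $W_\zeta$ is nontrivial and irreducible.

*Injectivity.* By irreducibility, it suffices to show that $V_1/V_0$ is not a root of unity. A root of unity $\omega\neq1$ with residue 1 has $v(\omega-1)=2^{-j}$ for some $j\ge0$. So the only possibility is $N=2$ and $V_1=-V_0$. But then $E'(V_0)=2V_0$ and $b_\zeta=1$, which is excluded.

*The invariant.* The representation $W_\zeta$ determines $N$ through its dimension, and the splitting field of $E$ through its kernel. The group $\Gamma$ is solvable, being a local Galois group. By P. Hall's theorem, its subgroups of order $N-1$ are conjugate. So $W_\zeta$ determines $L$ up to $K$-isomorphism.

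For any uniformizer $\pi_1$ of $L$, with minimal polynomial $E_1$, consider
$$(E_1'(\pi_1)/2)^N\big/(E_1(0)/2)^{N-1}.\tag{4.5}$$
For $\pi_1=\pi_0$ its residue is $\theta_\zeta$. In general $\pi_1=\phi(\pi_0)$, where $\phi\in\mathcal O[X]$, $\phi(0)\in2\mathcal O$, and $\phi'(0)$ has a nonzero residue $\lambda$. For distinct conjugates $\pi',\pi''$ of $\pi_0$, both $\phi(\pi')/\pi'$ and $(\phi(\pi')-\phi(\pi''))/(\pi'-\pi'')$ have residue $\lambda$. Passing from $\pi_0$ to $\pi_1$ therefore multiplies $E_1(0)$ and $E_1'(\pi_1)$ by units with residues $\lambda^N$ and $\lambda^{N-1}$. The residue of (4.5) is unchanged, so $\theta_\zeta$ depends only on $L/K$. ∎

## 5. Almost all moduli are generic

Call $f$ *generic* if its type is admissible and the following hold.

* **(G1)** For every good $\zeta$ with $N\ge2$, we have $s_\zeta\ne0$ and $b_\zeta\notin\mathbb F_2$.
* **(G2)** If $\zeta,\zeta'$ are good, have the same $N\ge2$, and $\zeta'\ne\zeta^{\pm1}$, then $\theta_\zeta\ne\theta_{\zeta'}$.
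* **(G3)** If $A$ is a nonempty set of at most $w$ good elements, no two inverse to each other, then $\sum_{\zeta\in A}r_\zeta\notin\mathbf k_0$.

**Proposition 5.1.** *Among the polynomials of any given admissible type, all but a proportion $O(e^{-\sqrt y})$ are generic.*

*Proof.* Every owner has degree greater than $y$. By (A1), the factors of such degrees have distinct degrees. They are therefore independent, uniformly distributed primes.

*Step 1: linear algebra.* Consider an owner of even degree $d$, so that $h=d/2-1\ge m-1$. Define $D_k\in\mathbb F_2[X]$ by $D_k(u+u^{-1})=u^k+u^{-k}$. For $k\geq1$, it is monic of degree $k$ and vanishes at 0. Hence $\mathbf e\mapsto H=\sum_{k\le h}e_kD_k$ is a linear bijection onto the multiples of $X$ of degree at most $h$.

Put $z=\zeta+\zeta^{-1}\neq0$. Since $\zeta^{d/2}=1$, equations (2.1) and (4.4) give
$$s_\zeta=H(z)+\epsilon_1,\qquad b_\zeta=zH'(z)+\epsilon_2.\tag{5.1}$$
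Here $\epsilon_1,\epsilon_2\in\mathbb F_2$ may depend on $f$ and the owner, but not otherwise on $\zeta$. Each event in Steps 2 and 3 involves at most two owners. Summing over all values of the $\epsilon$'s costs a bounded factor, so we treat them as constants.

Let $\varphi$ be the minimal polynomial of $z$ over $\mathbb F_2$. The map $H\mapsto(H(z),H'(z))$ identifies $\mathbb F_2[X]/(\varphi^2)$ with $\mathbb F_2(z)^2$ as vector spaces. The elements of $\mu_m\setminus\{1\}$ give only $(m-1)/2$ values of $z$. So the distinct polynomials $\varphi^2$ arising from this owner have total degree at most $m-1\le h$. By the Chinese remainder theorem, the affine map
$$\mathbf e\longmapsto(s_\zeta,b_\zeta)\in\mathbb F_2(z)^2$$
is surjective. Moreover, two such maps with nonconjugate $z$ are jointly surjective.

Write $Q=|\mathbb F_2(z)|$. By (3.1), $z\notin\mathbf k_0$, and so $Q>2^y$.

*Step 2: condition (G1).* At most $3Q$ values of $(s_\zeta,b_\zeta)$ are forbidden. By Lemma 2.2, each has probability $O(Q^{-6/5})$. So (G1) fails at $\zeta$ with probability $O(Q^{-1/5})$.

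*Step 3: condition (G2).* We bound the probability that (G1) holds and (G2) fails. With $a=s_\zeta/b_\zeta$, we have
$$(s_\zeta,b_\zeta)=\theta_\zeta\cdot(a^N,a^{N-1}).\tag{5.2}$$

Suppose first that $\theta_\zeta$ lies in a proper subfield $\mathbf k'$ of $\mathbb F_2(z)$, of size $Q'\le\sqrt Q$. Then $(s_\zeta,b_\zeta)\in a^N\mathbf k'\times a^{N-1}\mathbf k'$. This subspace has index $(Q/Q')^2$ and depends only on $a$ modulo $\mathbf k'^\times$. There are at most $2Q/Q'$ such subspaces. By Lemma 2.2, the probability is
$$\ll (Q/Q')^{1-6/5}\le Q^{-1/10}.$$

Now suppose that every $\theta_\zeta$ generates its field $\mathbb F_2(z)$, and that $\zeta,\zeta'$ violate (G2). Then $z\neq z'$ and $\mathbb F_2(z)=\mathbb F_2(z')$. If $z'=\tau z$ for an automorphism $\tau$, then $\zeta,\zeta'$ have the same owner, and (5.1) gives $\tau\theta_\zeta=\theta_{\zeta'}=\theta_\zeta$. This forces $z'=z$. So $z$ and $z'$ are not conjugate.

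By (5.2), for some $\lambda\in\mathbb F_2(z)^\times$,
$$(s_{\zeta'},b_{\zeta'})=(\lambda^Ns_\zeta,\lambda^{N-1}b_\zeta).$$
For fixed $\lambda$, this is an affine condition of codimension $2\log_2Q$ on the spins of the owner of $\zeta'$. This follows from joint surjectivity if the owners coincide, and by conditioning on the owner of $\zeta$ otherwise. Summing over $\lambda$ gives probability $O(Q^{-1/5})$.

Summing over $\zeta$, $\zeta'$ and subfields, (G1) or (G2) fails with probability $O(n^22^{-y/10})$.

*Step 4: condition (G3).* Fix $A$. Choose a factor $f_i$ owning some element of $A$, and condition on all other factors. Let $\Xi\subset\mu_m$ consist of the elements $\zeta^{\pm N}$, for $\zeta\in A$ owned by $f_i$. These elements are distinct and lie outside $\mathbf k_0$, and $|\Xi|\le2w$. Put $p_k=\sum_{\xi\in\Xi}\xi^k$. By (2.1) and (4.2),
$$\sum_{\zeta\in A}r_\zeta\in\sum_{k=1}^{(m-1)/2}e_{Nk}(f_i)\,p_k+\beta+\mathbb F_2,$$
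where $\beta$ is fixed by the conditioning. All the indices $Nk$ are at most $h$.

Fix $\xi_0\in\Xi$ and put $D=\lfloor y/(2w)\rfloor$. By (3.1), we can successively choose $\tau_1,\dots,\tau_D\in\operatorname{Gal}(\mathbf k/\mathbf k_0)$ with
$$\tau_j\xi_0\notin\Xi\cup\tau_1\Xi\cup\dots\cup\tau_{j-1}\Xi.$$
Consider the functions $k\mapsto\tau_jp_k-p_k$ on $\mathbb Z/m$. The character $k\mapsto(\tau_j\xi_0)^k$ occurs in the $j$th function and in no earlier one. So the functions are linearly independent over $\mathbf k$. They are even and vanish at 0, so they remain independent on $1\le k\le(m-1)/2$.

The matrix $(\tau_jp_k-p_k)_{j,k}$ thus has $D$ columns that are independent over $\mathbf k$, and hence over $\mathbb F_2$. So the $\mathbb F_2$-linear map
$$\mathbf e\longmapsto\Bigl(\sum_ke_{Nk}(\tau_jp_k-p_k)\Bigr)_{j\le D}$$
has rank at least $D$. The event $\sum_A r_\zeta\in\mathbf k_0$ prescribes its value, and so has probability $O(2^{-3D/5})$. There are at most $(n+1)^w$ sets $A$. Since $D\gg y^{2/3}$ and $w\ll y^{1/3}$, the total is $O(e^{-\sqrt y})$. ∎

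## 6. Relations between the zeros

Let $f$ be generic. For a zero $u$ of $Z_f$, put $\gamma_u=1/(\sqrt q\,u)$. Choose one element from each pair $\{\zeta,\zeta^{-1}\}$ of good residues, and let $\Omega$ be the union of the chosen clusters. The good zeros are the elements of $\Omega$ and their complex conjugates. Let $M_0\subset\mathbb C^\times$ be the group generated by $-1$ and the $\gamma_u$ with $u$ a bad zero of $Z_f$.

The next proposition is our substitute for LI.

**Proposition 6.1.** *Every good zero is simple. Suppose that $k\in\mathbb Z^\Omega$ and $\prod_{u\in\Omega}\gamma_u^{k_u}\in M_0$. Then:*

*(i) $k$ is constant on each cluster;*

*(ii) if $k\ne0$, then $k$ is nonzero on more than $w$ clusters.*

*Proof.* Simplicity is clear when $N=1$, and follows from Lemma 4.2 when $N\ge2$.

Let $F/\mathbb Q_2$ be the Galois extension generated by the bad roots. Its Galois group acts on their residues through a group of $y$-smooth order. The kernel of this action preserves each cluster, so it embeds in a product of symmetric groups on at most $y$ letters. Hence $[F:\mathbb Q_2]$ is $y$-smooth, and the residue field of $F$ lies in $\mathbf k_0$.

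Taking logarithms shows that $k$ belongs to
$$\mathcal R=\Bigl\{k\in\mathbb Q^\Omega:\sum_u k_u\log u\in F\Bigr\},$$
which is an $I$-stable subspace.

(i) The representation $\mathbb Q^\Omega$ is the direct sum of its invariants, which are the vectors constant on clusters, and of the $W_\zeta$. By Lemma 4.2 and (G2), these $W_\zeta$ are nontrivial, irreducible and pairwise nonisomorphic. So if $\mathcal R$ contains a noninvariant vector, it contains some $W_\zeta$.

By (3.1), there is $\tau\in\operatorname{Gal}(\overline{\mathbb Q}_2/F)$ with $\tau\zeta\ne\zeta^{\pm1}$. The logarithmic image of $W_\zeta$ lies in $F$, so it is fixed by $\tau$. It therefore equals the logarithmic image of $W_{\tau\zeta}$. Both logarithm maps are injective and $I$-equivariant, so $W_\zeta\cong W_{\tau\zeta}$. This contradicts Lemma 4.2 and (G2).

(ii) Divide $k$ by the greatest common divisor of its entries; it still lies in $\mathcal R$. Let $A\ne\varnothing$ be the set of $\zeta$ on whose cluster $k$ is now odd, and put $r=\sum_{\zeta\in A}r_\zeta$. By (4.3), the element $\frac12\sum k_u\log u$ of $F$ has residue $r+r^2$. So $r+r^2\in\mathbf k_0$, and (3.1) gives $r\in\mathbf k_0$. By (G3), $|A|>w$. ∎

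By Lemma 3.1 and Proposition 5.1, it suffices to prove Theorem 1(a)–(c) for generic $f$. This also covers the assertion about prime moduli.

Part (b) follows from (4.1) and Proposition 6.1. For (c), omit one zero from each cluster in $\Omega$. By (i), the remaining $\gamma_u$ are multiplicatively independent. Their number is at least
$$\tfrac12\sum_i(N_i-1)(m_i-T)\ge\tfrac12\sum_i(d_i-m_i)-B.$$

## 7. The bias

We now prove Theorem 1(a) for generic $f$.

### 7.1. The limiting distribution

Logarithmic differentiation of $\mathcal L_f$ gives
$$\sum_{l\deg P=k}\deg P\cdot\chi_f(P)^l=-q^{k/2}\sum_j\gamma_j^k-(n-1-2g).\tag{7.1}$$
As $k\to\infty$ with $f$ fixed, the terms with $l=2$ contribute $(1+o(1))q^{k/2}$ for even $k$. The terms with $l\ge3$ contribute $o(q^{k/2})$. Also $\sum_{j\le k}a^j/j\sim(1-a^{-1})^{-1}a^k/k$ for $|a|>1$. So in either race
$$-\frac{k}{q^{k/2}}\sum_P\chi_f(P)=\frac{c(1)+c(-1)(-1)^k}{2}+\sum_jc(\gamma_j)\gamma_j^k+o(1).\tag{7.2}$$
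Here $c(\gamma)=1$ when we sum over $\deg P=k$, and $c(\gamma)=(1-q^{-1/2}\bar\gamma)^{-1}$ when we sum over $\deg P\le k$. In both cases $\frac12\le|c(\gamma)|\le3$ and $c(\bar\gamma)=\overline{c(\gamma)}$.

Let $M$ be the discrete group generated by $-1$ and the $\gamma_j$. By Weyl's criterion, the characters $\gamma\mapsto\gamma^k$ equidistribute in its compact dual $\widehat M$. For Haar-random $\psi\in\widehat M$, put
$$X=\frac{c(1)+c(-1)\psi(-1)}2+\sum_jc(\gamma_j)\psi(\gamma_j).$$
We show below that $\mathbb P(X=0)=0$. By (7.2), ties then have density zero, and the required density is $\mathbb P(X>0)$.

Write $c_u=c(\gamma_u)$ and $z_u=\psi(\gamma_u)$. Split $X=X_0+X_1$, where
$$X_1=\sum_{u\in\Omega}2\operatorname{Re}(c_uz_u).$$
By (4.1), $|X_0|\ll B$. Put
$$\mu=\mathbb EX_0=c(1)(\nu_f+\tfrac12),\qquad \sigma^2=2\sum_{u\in\Omega}|c_u|^2\asymp n,\qquad t_0=y^{1/8}n^{-1/2}.$$

### 7.2. Small frequencies

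Let $\widetilde X_1$ be obtained from $X_1$ by replacing the $z_u$ with uniform points of the unit circle, independent of each other and of $X_0$.

Then $X$ and $X_0+\widetilde X_1$ have the same moments up to order $w$. Indeed, each monomial in such a moment has the form $\psi(\gamma\prod\gamma_u^{k_u})$, with $\gamma\in M_0$ and at most $w$ nonzero exponents $k_u$. By Proposition 6.1(ii), its mean vanishes unless $k=0$, exactly as in the independent model.

By Khintchine's inequality, the common $w$th moment is at most $(Cwn)^{w/2}$, with $C$ absolute. Since $w$ is even, Taylor's theorem gives
$$\Bigl|\mathbb Ee^{itX}-\mathbb Ee^{itX_0}\prod_{u\in\Omega}J_0(2|c_u|t)\Bigr|\le\bigl(C't\sqrt{n/w}\bigr)^w\qquad(t>0),\tag{7.3}$$
where $J_0$ is the Bessel function and $C'$ is absolute. As $t_0\sqrt{n/w}\ll y^{-1/24}$, the integral of the right side against $dt/t$ over $[0,t_0]$ is $O(n^{-10})$.

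### 7.3. Large frequencies

Partition each cluster in $\Omega$ with $N\ge2$ into pairs. Call the resulting pairs $(u_j,u_j')$, for $1\le j\le\ell$. By (A2)–(A4), $\ell\gg ny^{-1/10}$.

Let $\omega_1,\dots,\omega_\ell$ be points of the unit circle. By Proposition 6.1(i), there is a character of $M$ that sends $\gamma_{u_j}$ to $\omega_j$ and $\gamma_{u_j'}$ to $\bar\omega_j$, and is trivial on $M_0$ and on the other $\gamma_u$ with $u\in\Omega$. Multiplying $\psi$ by this character preserves Haar measure. It replaces $X$ by
$$X'+\sum_{j\le\ell}2\operatorname{Re}(a_j\omega_j),\qquad a_j=c_{u_j}z_{u_j}+\overline{c_{u_j'}z_{u_j'}},\tag{7.4}$$
where $X'$ does not depend on the $\omega_j$.

By Proposition 6.1(ii), $\gamma_{u_1}\gamma_{u_1'}$ has infinite order. So $z_{u_1}z_{u_1'}$ is uniform on the circle, and $a_1\ne0$ almost surely. Averaging (7.4) over $\omega_1$ gives $\mathbb P(X=0)=0$.

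Now put
$$Y=\sum_{j\le\ell}2\operatorname{Re}(c_{u_j}c_{u_j'}z_{u_j}z_{u_j'}),\qquad\mathcal E=\{|Y|\le\ell/4\}.$$
As in §7.2, the 24th moment of $Y$ equals that of a sum of $\ell$ independent bounded variables of mean zero. It is therefore $O(\ell^{12})$, and
$$\mathbb P(\mathcal E^c)\ll\ell^{-12}\ll n^{-11}.\tag{7.5}$$
On $\mathcal E$ we have $\sum|a_j|^2\ge\ell/2+Y\ge\ell/4$. Since $|a_j|\le6$, at least $\ell/192$ of the $a_j$ satisfy $|a_j|\ge1/4$.

We have $J_0(t)=1-t^2/4+O(t^4)$, $|J_0(t)|<1$ for $t\neq0$, and $J_0(t)\ll|t|^{-1/2}$. So $|J_0(t)|$ is bounded by a fixed negative power of $1+t^2$. The event $\mathcal E$ is invariant under the characters above. Averaging (7.4) over all the $\omega_j$ therefore gives
$$|\mathbb E(\mathbf 1_{\mathcal E}e^{itX})|\le\mathbb E\Bigl(\mathbf 1_{\mathcal E}\prod_j|J_0(2|a_j|t)|\Bigr)\le(1+t^2/4)^{-\kappa_0\ell},\tag{7.6}$$
for an absolute $\kappa_0>0$. Since $\ell t_0^2\gg y^{3/20}$, the integral of this bound against $dt/t$ over $[t_0,\infty)$ is $O(n^{-10})$.

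### 7.4. Fourier inversion

By dominated convergence,
$$\mathbb E(\mathbf 1_{\mathcal E}\operatorname{sgn}X)=\frac2\pi\int_0^\infty\mathbb E(\mathbf 1_{\mathcal E}\sin tX)\frac{dt}t.$$
We discard the range $t>t_0$ using (7.6). In the remaining range we remove $\mathbf 1_{\mathcal E}$, using (7.5) and $|\sin tX|\ll tn$. Applying (7.3) then gives
$$\mathbb P(X>0)-\frac12=\frac1\pi\int_0^{t_0}\mathbb E(\sin tX_0)\prod_{u\in\Omega}J_0(2|c_u|t)\frac{dt}t+O(n^{-10}).$$
For $t\le t_0$ we have $\mathbb E\sin tX_0=\mu t+O(B^3t^3)$, and the product is $e^{-\sigma^2t^2/2}(1+O(nt^4))$. Hence
$$\mathbb P(X>0)=\frac12+\frac{\mu}{\sigma\sqrt{2\pi}}+O(B^3n^{-3/2}).\tag{7.7}$$

By (4.1), $\sigma^2=\sum_j|c(\gamma_j)|^2+O(B)$. In the first race this is $n+O(B)$. In the second,
$$|c(\gamma)|^2=\frac q{q-1}\sum_{k\in\mathbb Z}q^{-|k|/2}\gamma^k.$$
The left side of (7.1) is at most $q^k$ in absolute value, so $|\sum_j\gamma_j^k|\le\min(n,2q^{|k|/2})$ for $k\ne0$. The terms with $k\ne0$ thus contribute $O(\log n)$, and $\sigma^2=\frac q{q-1}n+O(B)$. In this race $c(1)=\sqrt q/(\sqrt q-1)$. Substituting into (7.7) proves (a), and completes the proof of Theorem 1. ∎

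*Proof of Corollary 2.* For generic $f$ we have $0\le\nu_f\le B$, so both densities lie in $(\frac12,1)$ for large $n$. When $c\equiv1$, the main term of (7.2) is $\Delta_f(k)$. Since $\mathbb P(X=0)=0$ and $\frac12<\mathbb P(X>0)<1$, none of the three exceptional biases occurs.

The mean number of prime factors of degree $d$ is at most $q^d|\mathcal H_{n-d}|/(d|\mathcal H_n|)$, which equals $1/d$ for $d\le n-2$. So
$$\mathbb E\sum_im_i\le\sum_{d\le n}2^{-v(d)}+O(1)=\tfrac23n+O(1).$$
Theorem 1(c) now gives $\mathbb E\rho_f\ge n/6-o(n)$. ∎

## 8. Full linear independence

We prove Theorem 3. Here $n=2g+2$, and $g\ge3$ is odd.

*The proportion.* The polynomial $\Phi=[1][3]\cdots[n/2-1]$ has a simple root, and its degree is at most $q^{n/2+1}/(q^2-1)$. By (2.2), the mean of $\chi_f(\Phi)$ over primes of degree $n$ is at most $q/(q^2-1)+O(q^{-n/2})$ in absolute value. This gives the stated proportion.

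*An Eisenstein polynomial.* Proposition 2.1 with $u=1+X$ reads
$$X(q-1+qX)Z_f(1+X)\equiv1-(1+X)^n+2S(1+X)\pmod4.$$
Thus $Z_f(1+X)\equiv X^{2g}\pmod2$. The coefficient of $X^2$ on the left is $(q-1)Z_f'(1)+qZ_f(1)\equiv Z_f(1)\pmod4$. Since $8\mid n$, we have
$$\tbinom n2\equiv0\pmod4,\qquad\tbinom{n/2}2\equiv0\pmod 2,\qquad\tbinom k2+\tbinom{n-k}2\equiv k\pmod2.$$
Comparing coefficients of $X^2$ and using (2.1) gives
$$Z_f(1)\equiv2\sum_{k<n/2,\ k\text{ odd}}e_k(f)\pmod4.$$
So under (1.1), $Z_f(1+X)$ is Eisenstein at 2. The group $I$ therefore acts transitively on the $2g$ inverse zeros $\alpha_j,\ q/\alpha_j$, where $\alpha_j=\sqrt q\,\gamma_j$ for $j\le g$. Also $v(\alpha_j-1)=1/(2g)$, which gives
$$v(\alpha_j^2\pm q)=1/g.\tag{8.1}$$

*Distinct quadratic extensions.* The $g$ numbers $\beta_j=\alpha_j+q/\alpha_j$ form one $I$-orbit, and have valuation $1/g$. As $g$ is odd, each generates the unique extension $L=K(2^{1/g})$ of $K$ of degree $g$. For $i\ne j$, the residue of $\beta_i/\beta_j$ is a nontrivial $g$th root of unity.

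The quadratic extension $K(\alpha_j)/L$ is generated by a square root of
$$1-\frac{4q}{\beta_j^2}=\Bigl(1+\frac2{\beta_j}\Bigr)^2(1+\epsilon_j),\qquad\epsilon_j=-\frac4{\beta_j}\cdot\frac{1+(q+1)/\beta_j}{(1+2/\beta_j)^2}.$$
The last fraction has residue 1. So for $i\ne j$, the quotient $(1+\epsilon_i)/(1+\epsilon_j)$ has the form $1+\epsilon$ with $v(\epsilon)=2-1/g$.

Such an element is not a square in $L$. Indeed, suppose $\epsilon=2a+a^2$ with $a\in L$. If $v(a)\ge1$, then $v(\epsilon)\ge2$. If $v(a)<1$, then $v(\epsilon)=2v(a)\in\frac2g\mathbb Z$. Both are impossible. Hence the $g$ quadratic extensions $K(\alpha_j)/L$ are distinct.

*Independence.* Let $I$ act on $\mathbb Q^g$ by signed permutations, the two signs of the $j$th basis vector corresponding to $\alpha_j$ and $q/\alpha_j$. The subgroup fixing $L$ acts on the coordinate lines by distinct characters, and $I$ permutes these lines transitively. So $\mathbb Q^g$ is irreducible.

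The map
$$\mathbb Q^g\to\overline{\mathbb Q}_2,\qquad k\mapsto\sum_jk_j\log(\alpha_j^2/q)$$
is $I$-equivariant. By (8.1), $v(\alpha_j^2/q-1)=1/g$, which is not a power of $1/2$. So $\alpha_j^2/q$ is not a root of unity, and the map is nonzero. By irreducibility it is injective. Since $\alpha_j^2/q=\gamma_j^2$, this proves LI.

Finally, LI implies that for every $k\ge1$ the $k$th powers of the $2g$ conjugate inverse zeros are distinct. So the characteristic polynomial of Frobenius is irreducible over $\mathbb Q$ after every finite extension of $\mathbb F_q$, and the Jacobian is absolutely simple. ∎

## References

[BDKL] A. Bailleul, L. Devin, D. Keliher, W. Li, *Exceptional biases in counting primes over function fields*, arXiv:2302.13665.

[BF] H. M. Bui, A. Florea, *Zeros of quadratic Dirichlet L-functions in the hyperelliptic ensemble*, Trans. Amer. Math. Soc. 370 (2018); arXiv:1605.07092.

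[Ch] B. Cha, *Chebyshev's bias in function fields*, Compos. Math. 144 (2008).

[C+] E. Costa, R. Donepudi, R. Fernando, V. Karemaker, C. Springer, M. West, *Restrictions on Weil polynomials of Jacobians of hyperelliptic curves*, arXiv:2002.02067.

[ELS] J. Ellenberg, W. Li, M. Shusterman, *Nonvanishing of hyperelliptic zeta functions over finite fields*, Algebra Number Theory 14 (2020).

[FIMR] J. Friedlander, H. Iwaniec, B. Mazur, K. Rubin, *The spin of prime ideals*, Invent. Math. 193 (2013).

[FJ] D. Fiorilli, F. Jouve, *Unconditional Chebyshev biases in number fields*, arXiv:2012.12245.

[FM] D. Fiorilli, G. Martin, *Inequities in the Shanks–Rényi prime number race: an asymptotic formula for the densities*, J. reine angew. Math. 676 (2013).

[Gi] K. Girstmair, *Linear relations between roots of polynomials*, Acta Arith. 89 (1999).

[Ha] C. Hall, *Hasse–Weil zeta functions modulo a prime*, arXiv:2606.05340.

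[Ko] E. Kowalski, *The large sieve, monodromy and zeta functions of algebraic curves, II: independence of the zeros*, Int. Math. Res. Not. (2008); arXiv:0807.2118.

[KPS] P. Koymans, C. Pagano, M. Shusterman, *Chowla's non-vanishing conjecture over $\mathbb F_q(T)$*, arXiv:2609.11855.

[LN] R. Lidl, H. Niederreiter, *Finite Fields*, 2nd ed., Cambridge University Press, 1997.

[PG] C. Perret-Gentil, *Roots of L-functions of characters over function fields, generic linear independence and biases*, Algebra Number Theory 14 (2020); arXiv:1903.05491.

[RS] M. Rubinstein, P. Sarnak, *Chebyshev's bias*, Experiment. Math. 3 (1994).
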